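# Finitary isomorphisms of Markov processes and of Brownian motions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nondegenerate stationary Markov process with càdlàg paths in a Polish space is finitarily isomorphic to a Poisson point process if and only if it is exponentially β-mixing. In particular, reflected Brownian motion in a bounded domain of any dimension is finitarily isomorphic to a Poisson process if and only if the domain satisfies the Poincaré inequality. For Lipschitz domains and closed manifolds we construct isomorphisms whose coding radii decay at any exponential rate below the spectral gap of the target. This threshold is sharp whenever the gap of the target is not an eigenvalue of the source.

## 1. Introduction

A *factor map* between stationary processes is a measurable map that carries one law to the other and commutes with all time shifts on a set of full measure. Its *coding radius* $R$ is the least integer $r\ge1$ such that the input on $[-r,r]$ determines the output on $[0,1]$, in the sense that the conditional law of this output is a point mass. Up to null sets, $R$ is the smallest coding window in the sense of [KS].

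The map is *finitary* if $R<\infty$ a.s. It has *exponent* $\gamma$ if $\mathbb P(R>r)=O(e^{-\gamma r})$. We write $X\cong Y$ if there is a finitary isomorphism with finitary inverse. Let $\Pi$ be the rate-one Poisson process on $\mathbb R$. By [SW], the rate does not affect its class under $\cong$.

### Previous results

Ornstein and Shields [OS] proved that reflected Brownian motion on a bounded region is a Bernoulli flow. Kosloff and Soo [KS] proved that the reflected Brownian motions on $[0,h]$ and $[0,qh]$ are finitarily isomorphic for rational $q$. They asked whether Brownian motions reflected on bounded regions are finitarily isomorphic to $\Pi$.

The strongest result so far is due to Spinka [Sp1]. He characterized the renewal processes that are finitarily isomorphic to $\Pi$. He deduced that $X\cong\Pi$ for reflected Brownian motion on any bounded interval, and for irreducible exponentially recurrent chains with countably many states. His coding radii have exponential tails, at an unspecified rate. In discrete time, the countable-state theory is due to Rudolph [Ru], Angel and Spinka [AS], and Spinka [Sp2]; see also [CGT, Theorem 4.8].

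Spinka's theorem requires regeneration times that can be read from the path. In these applications they are return times to a fixed state. Brownian motion in dimension $d\ge2$ does not hit a given point. Apart from products of one-dimensional examples, I know of no earlier result for it.

### New results

Throughout, a *Markov process* is a stationary process $X=(X_t)_{t\in\mathbb R}$, with càdlàg paths in a Polish space, whose past and future are conditionally independent given $X_0$. We assume that the law $\rho$ of $X_0$ is not a point mass. No Feller, strong Markov or irreducibility assumption is made. Put
$$\beta(t)=\sup_A\big|\mathbb P((X_0,X_t)\in A)-(\rho\otimes\rho)(A)\big|.$$

**Theorem A.** *For a Markov process $X$, the following are equivalent.*

1. *$X$ is a finitary factor of $\Pi$.*
2. *$\beta(t)$ decays exponentially.*
3. *$X\cong\Pi$.*

*When they hold, the isomorphism and its inverse can be chosen to have positive exponents.*

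Let $D\subset\mathbb R^d$ be a bounded domain, that is, a bounded connected open set. Stationary reflected Brownian motion in $D$ is the continuous Markov process in $\overline D$ with $\rho$ uniform on $D$ and Dirichlet form $\frac12\int|\nabla f|^2d\rho$ on $W^{1,2}(D)$. It exists for every such $D$; see [BC, Section 1].

**Corollary B.** *Let $X$ be stationary reflected Brownian motion in a bounded domain $D\subset\mathbb R^d$. If $D$ satisfies the Poincaré inequality*
$$\operatorname{Var}_\rho f\le C\int|\nabla f|^2d\rho\qquad(f\in W^{1,2}(D)),$$
*then $X\cong\Pi$. Otherwise $X$ is not even a finitary factor of $\Pi$.*

Thus the reflected Brownian motions in all bounded Lipschitz domains, of all dimensions, are finitarily isomorphic to one another. On the other hand, the Poincaré inequality fails for the classical planar "rooms and passages" domains when the passages are narrow enough. For those regions the answer to the question of Kosloff and Soo is negative.

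Our second theorem is new even for intervals. Call a Markov process *regular* if:

- it has continuous paths and is reversible and ergodic;
- $\rho$ has no atoms;
- for every $t>0$, the law of $(X_0,X_t)$ has a bounded density $p_t$ with respect to $\rho\otimes\rho$.

Examples are reflected Brownian motion in a bounded Lipschitz domain [BH] and Brownian motion on a closed connected Riemannian manifold. The negative of the generator of a regular process has discrete spectrum $0=\lambda_0<\lambda_1\le\cdots$. We call these numbers the *eigenvalues of $X$*, and write $\lambda(X)=\lambda_1$.

Let $\mathcal N$ be the Poisson process on $\mathbb R\times(0,\infty)\times[0,1]$ with Lebesgue intensity. Its coordinates are called time, height and mark. Shifts act on time.

**Theorem C.** *Let $X$ and $Y$ be regular, and let $\varepsilon>0$.*

*(a) There is an isomorphism $X\to\mathcal N$ with bounded coding radius whose inverse has exponent $\lambda(X)-\varepsilon$. No factor map from $\mathcal N$ or $\Pi$ to $X$ has an exponent greater than $\lambda(X)$.*

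*(b) There is an isomorphism $X\to Y$ with exponent $\lambda(Y)-\varepsilon$ whose inverse has exponent $\lambda(X)-\varepsilon$.*

*(c) If a factor map $X\to Y$ has exponent $\gamma$, then every eigenvalue of $Y$ below $\gamma$ is an eigenvalue of $X$, with at least the same multiplicity.*

In the setting of [KS], the eigenvalues for $[0,h]$ are $k^2\pi^2/(2h^2)$. So for every real $q>0$ there is an isomorphism from the motion on $[0,h]$ to the motion on $[0,qh]$ whose forward and inverse exponents are arbitrarily close to
$$\frac{\pi^2}{2q^2h^2}\qquad\text{and}\qquad\frac{\pi^2}{2h^2}.$$
If neither $q$ nor $1/q$ is an integer, neither value can be exceeded. We do not decide whether the thresholds themselves are attained.

### Method

The splitting technique of Nummelin [Nu] and Athreya and Ney [AN] creates regeneration times. However, it uses outside randomness, which an isomorphism does not have. The main step here is to show that a Markov process can absorb an independent Poisson process, invertibly and finitarily. Regular processes can do so with bounded radius.

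Extracting randomness by resampling between markers is an idea from [Ba, KS, Sp1]. We must carry it out without regeneration times and without the strong Markov property. Theorem C also uses coupling from the past [PW].

## 2. Conventions and tools

Write $(\theta_tx)_s=x_{t+s}$. The product $X\times Y$ is the independent pair. Let $\Pi^*$ be $\Pi$ with i.i.d. uniform marks in $[0,1]$. A measure without atoms is called *diffuse*.

All our maps and their inverses are given by Borel rules that commute with translations. The set on which a rule is defined and is undone by its inverse is therefore invariant. It suffices to check that this set has full measure.

For factor maps $\phi,\psi$ and positive integers $r,r'$, a union bound gives
$$\mathbb P(R_{\psi\circ\phi}>r+r')\le\mathbb P(R_\psi>r)+2r\,\mathbb P(R_\phi>r').\tag{1}$$
So composition preserves being finitary and having a positive exponent. Composing on either side with a map of bounded radius preserves any given exponent.

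**Lemma 1 (recoding).** *Let $K,K'$ be probability kernels from a common parameter space to standard Borel spaces. There are jointly measurable maps which, at each parameter where both measures are diffuse, carry $K$ to $K'$ and $K'$ to $K$, and are almost everywhere inverse to each other.*

*Proof.* Embed the spaces in $[0,1]$, and compose the distribution function of one measure with the quantile function of the other. ∎

We use two results from the literature.

**Spinka's theorem** ([Sp1, Theorem 5]). *Let $\Gamma$ be a stationary point process on $\mathbb R$ with marks in a standard Borel space. Suppose that the pairs (distance to the previous point, mark) are i.i.d. under its Palm measure. If the distance has an absolutely continuous law with exponential tails, then $\Gamma\cong\Pi$.*

By [Sp1, Remark 2], both maps have positive exponents. That remark is needed only for the last sentence of Theorem A.

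**Kendall's theorem** ([MT, Theorem 15.1.1]). *Let $(u_n)$ be the renewal sequence of a positive integer random variable $\ell$, with $u_n\to p>0$. Then $|u_n-p|$ decays exponentially if and only if $\ell$ has exponential tails.*

We also use three standard consequences of the Markov property.

- The number $\beta(t)$ equals the total variation distance between the law of $(X|_{(-\infty,0]},X|_{[t,\infty)})$ and the product of its marginals. So $\beta$ is nonincreasing, and $\beta(t)\to0$ implies ergodicity.
- A regular conditional law of $X|_{[0,\infty)}$ given $X_0=y$ provides transition kernels $P_t(y,\cdot)$ that are jointly measurable in $(t,y)$.
- Call $(x_{a+s})_{0\le s\le L}$ the *content* of the interval $(a,a+L)$. Given $X$ off this interval, the content has the *bridge law* $B_L(X_a,X_{a+L})$. Here $B_L$ is a fixed regular conditional law of $X|_{[0,L]}$ given $(X_0,X_L)$.

## 3. Regeneration with outside randomness

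The first two lemmas are versions of classical facts about small sets and splitting.

**Lemma 2.** *If $\beta(t)\to0$, there are $s>0$ and sets $A,B$ of positive $\rho$-measure such that $\operatorname{Law}(X_0,X_s)\ge\frac18\,\rho|_A\otimes\rho|_B$.*

*Proof.* Choose $t$ with $\beta(t)<1/8$. Let $f$ be the density of the absolutely continuous part of $\operatorname{Law}(X_0,X_t)$ with respect to $\rho\otimes\rho$. The set $\{f<1/2\}$ has product measure at most $2\beta(t)<1/4$. Hence
$$A=\{x:\rho\{y:f(x,y)<\tfrac12\}\le\tfrac14\},\qquad B=\{z:\rho\{y:f(y,z)<\tfrac12\}\le\tfrac14\}$$
have positive measure. For $x\in A$ and $z\in B$ we have $\int f(x,y)f(y,z)\rho(dy)\ge1/8$. The Markov property gives the claim with $s=2t$. ∎

Let $(Z_n)_{n\in\mathbb Z}$ be a stationary Markov chain whose coefficients $\beta_Z(n)$, defined as for $X$, tend to $0$. Suppose that $\operatorname{Law}(Z_0,Z_1)$ dominates a nonzero product measure $\mu\otimes\nu$. Let $g\in[0,1]$ be the density of $\mu\otimes\nu$ with respect to this law. With i.i.d. uniform variables $V_n$ independent of $Z$, set
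$$\xi_n=\mathbf 1\{V_n\le g(Z_{n-1},Z_n)\},\qquad p=\mathbb P(\xi_0=1)>0.$$
By ergodicity, $\xi_n=1$ infinitely often in both directions. Cut the sequence $(Z_n,\xi_n)$ into *blocks* just before each index with $\xi_n=1$.

**Lemma 3.** *Given $\xi_1=1$, the blocks are i.i.d. Moreover, the following are equivalent:*

*(a) $\beta_Z(n)$ decays exponentially;*

*(b) the block length $\ell$ has exponential tails;*

*(c) $\mathbb P(\xi_1=\dots=\xi_n=0)$ decays exponentially.*

*Proof.* Let $F$ be a bounded function of $(Z_j,V_j)_{j\le0}$, and $G$ a bounded function of $(Z_j,V_{j+1})_{j\ge1}$. Then
$$\mathbb E[F\xi_1G]=\int\mathbb E[F\mid Z_0=y]\,\mu(dy)\int\mathbb E[G\mid Z_1=z]\,\nu(dz).$$
So, given $\xi_1=1$, the sequences $(Z_j,\xi_j)_{j\le0}$ and $(Z_j,\xi_j)_{j\ge1}$ are independent. Under this conditioning the block sequence is stationary, because an induced transformation preserves measure. Hence it is i.i.d.

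The identity $\mathbb P(\xi_1=\dots=\xi_n=0)=p\sum_{k\ge n}\mathbb P(\ell>k)$ shows that (b) and (c) are equivalent.

Put $u_n=\mathbb P(\xi_n=1\mid\xi_0=1)$ for $n\ge0$. For $n\ge2$,
$$p\,|u_n-p|=\big|\mathbb E[g(Z_{-1},Z_0)g(Z_{n-1},Z_n)]-p^2\big|\le\beta_Z(n-1).$$
Thus $u_n\to p$, and Kendall's theorem shows that (a) implies (b).

Now assume (b). For $i\ge1$ and $j\ge0$ define
$$\mu_i=\mathbb P(Z_0\in\cdot\,,\ \xi_1=\dots=\xi_{i-1}=0,\ \xi_i=1),$$
$$\nu_j=\mathbb P(Z_j\in\cdot\,,\ \xi_1=\dots=\xi_j=0\mid\xi_0=1).$$
Their total masses $|\mu_i|$ and $|\nu_j|$ decay exponentially, and $\operatorname{Law}(Z_0)=\sum_i\mu_i=p\sum_j\nu_j$.

Set $u_k=0$ for $k<0$. On the event that the first and last indices in $\{1,\dots,n\}$ with $\xi=1$ are $i$ and $n-j$, the pair $(Z_0,Z_n)$ has distribution $u_{n-i-j}\,\mu_i\otimes\nu_j$. Therefore
$$\beta_Z(n)\le\mathbb P(\xi_1=\dots=\xi_n=0)+\sum_{i,j}|\mu_i|\,|\nu_j|\,|u_{n-i-j}-p|.$$
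By Kendall's theorem, for every small enough $c>0$ we have $|u_k-p|\le Ce^{-ck}$ for all $k\in\mathbb Z$. This gives (a). ∎

The next lemma is a form of Smorodinsky's return-time obstruction to finitary coding.

**Lemma 4.** *Let $X$ be a finitary factor of $\Pi$. Let $h$ be a $[0,1]$-valued function of the path on a bounded interval, with $\mathbb Eh(X)>0$. Then for every $s>0$, the quantity $\mathbb E\prod_{i=0}^{n-1}(1-h(\theta_{is}X))$ decays exponentially in $n$.*

*Proof.* For large $r$ there is an event $H$ with $\mathbb P(H^c)<\mathbb Eh(X)$ such that $h'=h(X)\mathbf 1_H$ is a function of $\Pi|_{[-r,r]}$. Then $\mathbb Eh'>0$. Fix an integer $k$ with $ks>2r$. Replace $h$ by $h'$, and keep only the factors with $k\mid i$. This can only increase the product, and the remaining factors are independent. ∎

**Proof that 1 implies 2 in Theorem A.** Outside an event of probability $\mathbb P(R>r)$, the variable $X_0$ equals a function of $\Pi|_{[-r,r]}$. Hence $\beta(t)\le4\mathbb P(R>r)$ for $t>2r$, and so $\beta(t)\to0$.

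By Lemma 2, we may apply Lemma 3 to $Z_n=X_{ns}$. Lemma 4, with $h(x)=g(x_0,x_s)$, gives condition (c). So $\beta(ns)$ decays exponentially, and by monotonicity so does $\beta(t)$. ∎

**Proposition 5.** *If $\beta$ decays exponentially, then $X\times\Pi^*\cong\Pi$, with positive exponents in both directions.*

*Proof.* Let $(t_i,V_i)$ be the points of $\Pi^*$, and put $\tau_i=t_i-t_{i-1}$. We work under the Palm measure $\mathbb P^0$. Under it, $t_0=0$, the $\tau_i$ are i.i.d. exponential, the $V_i$ are i.i.d. uniform, and $X$ keeps its law; these three objects are independent. Our rules commute with the shift of indices, so they transfer to the stationary process.

*The sampled chain.* The sequence $Z_i=(\tau_i,X_{t_i})$ is a stationary Markov chain. If $\beta(t)\le Ce^{-ct}$, conditioning on the gaps gives
$$\beta_Z(n)\le\mathbb E^0\beta(t_n)\le C(1+c)^{-n}.$$
By Lemma 2, $\operatorname{Law}(Z_0,Z_1)\ge\mu\otimes\nu$, where
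$$\mu(d\tau,dy)=\tfrac18e^{-\tau}d\tau\,\rho|_A(dy),\qquad\nu(d\tau,dz)=\mathbf 1_{\tau>s}\,e^{-\tau}d\tau\,(\rho|_BP_{\tau-s})(dz).$$
Define $\xi_i$ as above, using the marks $V_i$.

*Recoding the bridges.* Let $W_i$ be the content of $(t_{i-1},t_i)$. Given the whole sequence $(Z,\xi)$, the pairs $(W_i,V_i)$ are independent. Here $W_i$ is a bridge, and $V_i$ is uniform on an interval of positive length. The conditional law of the pair is therefore diffuse, and it depends only on $(Z_{i-1},Z_i,\xi_i)$.

Use Lemma 1, with this parameter, to recode $(W_i,V_i)$ as a uniform variable $U_i$. The $U_i$ are i.i.d. and independent of $(Z,\xi)$.

*The renewal process.* For consecutive indices $i<i'$ with $\xi_i=\xi_{i'}=1$, put a point at $t_{i'-1}$ with mark $(Z_j,\xi_j,U_j)_{i\le j<i'}$. Its distance from the previous point is $\tau_i+\dots+\tau_{i'-1}$, which is a function of its mark. Call this marked process $\Gamma$. Its Palm measure comes from $\mathbb P^0(\,\cdot\mid\xi_1=1)$, under which the marks are i.i.d. by Lemma 3.

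The distance $\sigma$ between points satisfies
$$\mathbb P(\sigma\in\cdot)\le p^{-1}\sum_{n\ge1}\mathbb P^0(t_n\in\cdot),\qquad\mathbb P(\sigma>2n)\le\mathbb P(\ell>n)+p^{-1}\mathbb P^0(t_n>2n).$$
So it is absolutely continuous, and by Lemma 3 it has exponential tails. Spinka's theorem gives $\Gamma\cong\Pi$.

From $\Gamma$ we read off all $t_i,Z_i,\xi_i,U_i$, and then decode all $(W_i,V_i)$. So $(X,\Pi^*)\mapsto\Gamma$ is an isomorphism. In either direction, the output on $[0,1]$ is determined by the input from the second point of $\Gamma$ left of $0$ to the first point of $\Gamma$ right of $1$. The length of this interval has exponential tails. ∎

## 4. Absorbing a Poisson process

In this section "path" means càdlàg path. If $X$ is continuous, it may equally be taken to mean continuous path.

### 4.1. Slots

A *slot system* has a countable set of types. Each type $c$ has numbers $L_c,\delta_c>0$ and $r_c\ge0$. It also has a Borel set $E_c$ of paths, membership in which depends only on the path on $[-r_c,L_c+r_c]$. To each path $x$ the system assigns a countable set $\mathcal S(x)$ of pairs $(t,c)$, in a Borel and translation-equivariant way. We require two properties.

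**(S1)** The intervals $[t-r_c,\ t+\delta_c+L_c+r_c]$, for $(t,c)\in\mathcal S(x)$, are pairwise disjoint.

**(S2)** Let $(t,c)\in\mathcal S(x)$ and $a\in[t,t+\delta_c]$. Then $\theta_ax\in E_c$. Moreover, $\mathcal S(x')=\mathcal S(x)$ for every path $x'$ that agrees with $x$ off $(a,a+L_c)$ and satisfies $\theta_ax'\in E_c$.

For $u\in(0,1)$, the *$u$-slots* are the intervals $(a,a+L_c)$ with $a=t+u\delta_c$ and $(t,c)\in\mathcal S(x)$. The *frame* consists of $\mathcal S(x)$ and the path off these slots.

For any $a$ and $c$, let $K_{a,c}(x)$ be the bridge law $B_{L_c}(x_a,x_{a+L_c})$, conditioned on the event that inserting the content into $x$ produces a path $x'$ with $\theta_ax'\in E_c$. It is defined when this event has positive probability. It depends only on the path on the *margins* $[a-r_c,a]$ and $[a+L_c,a+L_c+r_c]$.

The slots have random endpoints, at which the Markov property need not hold. Choosing $u$ generically removes this difficulty.

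**Lemma 6.** *For Lebesgue-almost every $u$, the contents of the $u$-slots of $X$ are conditionally independent given the frame, with laws $K_{a,c}(X)$.*

*Proof.* Fix a type $c$ and an integer $n$. By (S1), there is at most one $T\in[nL_c,(n+1)L_c)$ with $(T,c)\in\mathcal S(x)$. Let $\Omega_{c,n}$ be the event that there is one.

For deterministic $a$, define a Markov operator $\mathsf R_a$ on paths as follows. If $\theta_ax\in E_c$ and $K_{a,c}(x)$ is defined, resample the content of $(a,a+L_c)$ from $K_{a,c}(x)$. Otherwise do nothing. By the bridge property, $\mathsf R_a$ preserves the law of $X$.

Also, $K_{a,c}(X)$ is a.s. defined on the event $\{\theta_aX\in E_c\}$. By Fubini's theorem, for almost every $u$ it is a.s. defined at every $u$-slot.

Let $h$ be a bounded Borel function vanishing off $(0,1)$, and put
$$H_a=\mathbf 1_{\Omega_{c,n}}\,h\big((a-T)/\delta_c\big).$$
If $\mathsf R_a$ takes $x$ to $x'$, and either $H_a(x)$ or $H_a(x')$ is nonzero, then (S2) gives $\mathcal S(x)=\mathcal S(x')$. So $\mathsf R_a$ conserves $H_a$. For bounded Borel $f$ it follows that
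$$\mathbb E[H_af]=\mathbb E[H_a\,\mathsf R_af].$$
Integrate over $a$ and substitute $a=T+u\delta_c$. Since $h$ is arbitrary,
$$\mathbb E[\mathbf 1_{\Omega_{c,n}}f]=\mathbb E[\mathbf 1_{\Omega_{c,n}}\mathsf R_{T+u\delta_c}f]\qquad\text{for almost every }u.$$

Fix $u$ for which this holds for all $c,n$ and all $f$ in a countable measure-determining class. On $\Omega_{c,n}$, resampling the slot indexed by $(c,n)$ then preserves the law of $X$. It also leaves $\mathcal S(X)$ and the path off that slot unchanged. Hence $K_{a,c}(X)$ is the conditional law of its content given the frame and the contents of all other slots.

By (S1), the margins meet no slot, so this conditional law depends on the frame alone. Conditional independence follows. ∎

Fix $u$ as in Lemma 6. Call a slot *active* if its content is not an atom of $K_{a,c}(X)$.

**Lemma 7.** *Suppose that each active slot is assigned a bounded interval, its territory, by a Borel equivariant rule depending only on $\mathcal S(X)$ and the set of active slots. Suppose that a.s. the territories are disjoint and cover almost all of $\mathbb R$. Let $\mathcal P$ be $\Pi^*$ or $\mathcal N$. Then there is an isomorphism $x\mapsto(x',\eta)$ from $X$ to $X\times\mathcal P$ with the following properties.*

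- *The paths $x$ and $x'$ have the same frame and the same active slots, and they agree off the active slots.*
- *Given an active slot, its type, its territory and the path on its margins, the old content and the pair (new content, $\eta$ over the territory) determine each other.*

*Proof.* Condition on the frame, the set of active slots, and the contents of the inactive slots. By Lemma 6, the active contents remain independent. The law of each is the normalized diffuse part $K^\circ$ of $K_{a,c}(X)$.

For each active slot, use Lemma 1 to recode its content as a pair with law
$$K^\circ\otimes\operatorname{Law}(\mathcal P\text{ over the territory}).$$
Measure time from the left endpoint of the slot, so that the rule is equivariant.

The new contents have the same joint conditional law as the old ones. Hence they a.s. assemble into a path $X'$ with the law of $X$, with the same frame and the same active slots.

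Under the conditioning, the second components assemble into a copy $\eta$ of $\mathcal P$ that is independent of $X'$. Its conditional law does not depend on the conditioning, so $\eta$ and $X'$ are independent.

To invert the map, read the slots and territories from $X'$ and undo each recoding. ∎

### 4.2. Slots exist

**Proposition 8.** *If $\beta(t)\to0$, then $X\cong X\times\Pi^*$. If $X$ is also a finitary factor of $\Pi$, both maps have positive exponents.*

*Proof.* **Step 1: some bridges have a diffuse part.** Let $W=X|_{[0,1]}$. Since $\beta(t)\to0$ and $\rho$ is not a point mass, $W$ is nonconstant with positive probability.

Every atom $w$ of the law of $W$ is a constant path. Indeed, for any $\epsilon>0$, the events $\{(\theta_tX)|_{[0,1]}=w\}$, $0\le t\le\epsilon$, have the same positive probability, so two of them intersect. Thus $w$ has arbitrarily small periods, and right-continuity at $0$ makes it constant.

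Let $J$ be the set of triples $(y,w,z)$ such that $w$ is nonconstant and is an atom of the conditional law of $W$ given $X_{-t}=y$ and $X_{1+t}=z$. For fixed $(y,z)$ there are only countably many such $w$. So $J$ is null for $\rho\otimes\operatorname{Law}(W)\otimes\rho$, and consequently
$$\mathbb P((X_{-t},W,X_{1+t})\in J)\le2\beta(t).$$
If the bridges of length $2t+1$ were a.s. purely atomic, the left side would equal $\mathbb P(W\text{ is nonconstant})$. This is impossible for large $t$. We may therefore fix $L$ such that
$$G=\{x:\ x|_{[0,L]}\text{ is not an atom of }B_L(x_0,x_L)\}$$
has positive probability.

**Step 2: markers.** For an open set $O$ and $\delta\in(0,1]$, let $\Lambda_0(x)$ be the set of times $t$ such that
$$x_v\notin O\ \text{ for all }v\in[t-\delta,t),\qquad\inf\{v\ge t:x_v\in O\}=t.$$
Distinct points of $\Lambda_0(x)$ are more than $\delta$ apart. Whether $t\in\Lambda_0(x)$ depends only on $x|_{[t-1,t+1]}$.

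Every nonconstant path has $\Lambda_0(x)\ne\emptyset$ for some $O$ in a fixed countable base and some rational $\delta$. To see this, take $s<t$ with $x_s\ne x_t$, choose $O\ni x_t$ with $x_s\notin\overline O$, and consider the entrance time to $O$ after $s$. We can therefore fix $O$ and $\delta$ so that $\Lambda_0(X)$ has positive intensity. By ergodicity, it is a.s. unbounded in both directions.

**Step 3: rare markers.** For integers $r\ge1$, define the finite measure
$$Q_r(\cdot)=\mathbb E\,\#\{t\in\Lambda_0(X)\cap[0,1):(\theta_tX)|_{[-r,r]}\in\cdot\}.$$
We claim that some $Q_r$ has sets of arbitrarily small positive mass.

Otherwise each $Q_r$ is carried by a finite set. The last point $s\le-1$ of $\Lambda_0(X)$ is determined by $X|_{(-\infty,0]}$. Taking $r\ge L-s$, we see that $X|_{[0,L]}$ a.s. lies in a finite set determined by $s$. Its conditional law given $X$ off $(0,L)$ is then purely atomic, contrary to Step 1.

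Fix such an $r$, and a set $M$ with $0<(L+4r+2)\,Q_r(M)<\mathbb P(G)$. Put
$$\Lambda(x)=\{t\in\Lambda_0(x):(\theta_tx)|_{[-r,r]}\in M\}.$$
This process has intensity $Q_r(M)$. So it is a.s. unbounded in both directions, and the event
$$G'=G\cap\{\Lambda\cap[-2r-1,\ L+2r+1]=\emptyset\}$$
has positive probability.

**Step 4: the slot system.** Use a single type, with
$$L_c=L,\qquad\delta_c=1,\qquad r_c=2r,\qquad E_c=\{x:\Lambda(x)\cap[-r,L+r]=\emptyset\}.$$
For each integer $m>2r$, let
$$\mathcal S_m(x)=\{s+m:\ s\in\Lambda(x),\ \Lambda(x)\cap(s,\ s+m+L+2r+1]=\emptyset\}.$$
The intervals in (S1) lie in different gaps of $\Lambda(x)$, so they are disjoint. The first assertion of (S2) is immediate. For the second, a change of $x$ in $(a,a+L)$ can affect $\Lambda$ only in $[a-r,a+L+r]$, and neither path has a point of $\Lambda$ there. Thus each $\mathcal S_m$ is a slot system.

Suppose that $\theta_aX\in G'$. Let $s$ be the last point of $\Lambda(X)$ before $a$, and write $a=s+m+u$ with $m\in\mathbb Z$ and $u\in[0,1)$. Then $m>2r$ and $s+m\in\mathcal S_m(X)$. The content of $(a,a+L)$ is not an atom of the bridge law, so it is not an atom of any conditioning of that law on an event of positive probability.

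Since $\mathbb P(G')>0$, Fubini's theorem and countable additivity give an $m$ and a set of $u$ of positive measure for which $\mathcal S_m$ has an active $u$-slot with positive probability. Fix such an $m$, and such a $u$ that also satisfies Lemma 6. By ergodicity, active slots a.s. occur arbitrarily far in both directions.

**Step 5: conclusion.** Let the territory of an active slot run from its left endpoint to the left endpoint of the next active slot, and apply Lemma 7.

Whether an active slot starts at a given time is decided by the path within a fixed distance of that time. So both coding radii are at most a constant plus the larger of the distances from $[0,1]$ to the nearest active slots on its two sides. These distances are a.s. finite.

If $X$ is a finitary factor of $\Pi$, the distances have exponential tails. This follows from Lemma 4, applied to the indicator that an active slot starts in $[0,1]$. ∎

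## 5. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Clearly 3 implies 1, and Section 3 showed that 1 implies 2. Assume 2. Proposition 5 gives $X\times\Pi^*\cong\Pi$, so in particular $X$ is a finitary factor of $\Pi$. Proposition 8 then gives
$$X\cong X\times\Pi^*\cong\Pi.$$
By (1), the composite and its inverse have positive exponents. ∎

**Proof of Corollary B.** Here $P_t$ is the Neumann semigroup on $L^2(\rho)$. The Poincaré inequality says exactly that it has a spectral gap.

Suppose that $X$ is a finitary factor of $\Pi$. Then $\beta(t)\le Ce^{-ct}$. For bounded $f$ with mean zero,
$$\langle f,P_tf\rangle\le2\|f\|_\infty^2\,\beta(t).$$
So the spectral measure of $f$ is carried by $[c,\infty)$. Such functions are dense in the mean-zero subspace, and hence there is a gap.

Conversely, assume that there is a gap. For $f\in L^2(\rho)$, the function $P_1f$ lies in the domain of every power of the Neumann Laplacian. By interior elliptic regularity, $f\mapsto P_1f(x)$ is bounded on $L^2(\rho)$ for each $x\in D$. So $P_1$ has a density $p_1$. Also $P_tf\to\int f\,d\rho$ in $L^2$, and by approximation the same holds in $L^1$ for $f\in L^1$. By dominated convergence,
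$$\beta(1+t)=\tfrac12\int\|P_t[p_1(x,\cdot)]-1\|_1\,\rho(dx)\to0.$$

Take $s,A,B$ from Lemma 2, and apply the splitting of Lemma 3 to $Z_n=X_{ns}$. The operator
$$Qf=P_sf-\tfrac18\mathbf 1_A\int_Bf\,d\rho$$
satisfies $0\le Qf\le P_sf$ for $f\ge0$. Moreover,
$$\mathbb P(\xi_1=\dots=\xi_n=0)=\int Q^n1\,d\rho\le\|Q\|_{2\to2}^n.$$

Suppose that $\|Q\|_{2\to2}=1$. Then there are unit vectors $f_k\ge0$ with $\|Qf_k\|_2\to1$, and so $\|P_sf_k\|_2\to1$. The gap forces $f_k\to1$ in $L^2$. This gives $\|Q1\|_2=1$, which is false because $Q1=1-\frac18\rho(B)\mathbf 1_A$.

Thus $\|Q\|_{2\to2}<1$. By Lemma 3, $\beta$ decays exponentially, and Theorem A applies. ∎

## 6. Sharp coding radii

In this section $X$ is regular. We do not use Spinka's theorem.

Let $\varphi_i$ be orthonormal eigenfunctions for the eigenvalues $\lambda_i$. They are bounded, since $p_1$ is bounded. For every $\gamma>0$,
$$\Big\|p_t-\sum_{\lambda_i<\gamma}e^{-\lambda_it}\varphi_i\otimes\varphi_i\Big\|_\infty\le C_\gamma e^{-\gamma t}\qquad(t\ge1).\tag{2}$$
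Indeed, the function inside the norm is the kernel of $P_{1/2}P_{t-1}E_\gamma P_{1/2}$, where $E_\gamma$ is the spectral projection onto $[\gamma,\infty)$. The operator $P_{1/2}$ is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$.

### 6.1. Absorption with bounded radius

**Proposition 9.** *There is an isomorphism $X\to X\times\mathcal N$ such that both it and its inverse have coding radius at most $3$.*

*Proof.* Let $\mathcal A_0$ consist of the whole state space. For $k\ge1$, choose a countable family $\mathcal A_k$ of disjoint open *cells* of diameter at most $1/k$ that refines $\mathcal A_{k-1}$ and covers $\rho$-almost every point. To construct it, cover the space by countably many small open balls with null boundaries. Remove from each ball the closures of its predecessors, and intersect with the cells of $\mathcal A_{k-1}$.

A *sojourn of level $k$* of a continuous path $x$ is a component of $\{t:x_t\in A\}$ for some $A\in\mathcal A_k$. For $k\ge1$ it lies in a unique sojourn of level $k-1$, its *parent*. A *tile* is a sojourn of length at most $1$ whose parent has length greater than $1$. Since sojourns are nested or disjoint, distinct tiles are disjoint.

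*The tiles cover almost all of $\mathbb R$.* A fixed time a.s. lies in a sojourn of every level. If all these sojourns had length greater than $1$, the path would be constant on an interval. This has probability zero, because $X_s\ne X_t$ a.s. for all distinct rationals $s,t$. So a fixed time a.s. lies in a tile, and Fubini's theorem applies.

*The slot system.* For a tile $(s,s')$ with cell $A$, let $\ell$ be the largest number in $\{2^j:j\in\mathbb Z\}$ with $4\ell\le s'-s$. Put $(s+\ell,c)$ into $\mathcal S(x)$, where
$$c=(A,\ell),\qquad L_c=\delta_c=\ell,\qquad r_c=0,\qquad E_c=\{x:x([0,\ell])\subset A\}.$$
Since $[s+\ell,s+3\ell]$ lies in the tile, (S1) and the first assertion of (S2) hold.

For the second assertion, change $x$ on a compact subinterval of a tile $I$ of level $k$, keeping the path in the cell of $I$. All sojourns of level at most $k$ are unchanged. So are the sojourns of higher level outside $I$. Those of higher level inside $I$ are not tiles, either before or after the change. Hence $\mathcal S$ is unchanged.

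*All slots are active.* The law of $(X_0,X_{\ell/2},X_\ell)$ is absolutely continuous with respect to $\rho^{\otimes3}$, and $\rho$ is diffuse. So bridges of length $\ell$ are a.s. diffuse. By Fubini's theorem, for almost every $u$, a.s. every $u$-slot is active. Fix such a $u$ satisfying Lemma 6.

Let the territory of a slot be its tile. The set $\mathcal S(X)$ determines the left endpoints of the tiles. It also determines the right endpoint of each tile, as the infimum of the larger left endpoints. So Lemma 7 applies.

The tiles meeting $[0,1]$ lie in $[-1,2]$, and they and their cells are determined by the path on $[-2,3]$. Both maps act tile by tile. Their radii are therefore at most $3$. ∎

### 6.2. Invertible coupling from the past

**Proposition 10.** *For every $\gamma<\lambda(X)$, there is an isomorphism $X\times\mathcal N\to\mathcal N$ with bounded radius whose inverse has exponent $\gamma$.*

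*Proof.* Write $\lambda=\lambda(X)$. By (2), there is $C\ge e^\lambda$ such that, for every $\tau>0$ and $\rho$-almost every $y$,
$$P_\tau(y,\cdot)\ge q(\tau)\rho,\qquad\text{where }q(\tau)=\max(0,\,1-Ce^{-\lambda\tau}).\tag{3}$$

**Step 1: sparse times with bounded gaps.** Fix a large integer $L$. Let $\Lambda^-$ be the set of times $t$ of those points of $\mathcal N$ that have the least height among the points with time in $(t-L,t]$. Define $\Lambda^+$ in the same way using $[t,t+L)$, and let $\Lambda=\Lambda^-\cup\Lambda^+$. The lowest point over any open interval of length $2L$ gives a point of $\Lambda$. So all gaps of $\Lambda$ are at most $2L$.

Let $N^-=\#(\Lambda^-\cap[0,L/2))$, and let $H$ be the least height over $[-L/2,0)$. The points counted by $N^-$ lie in $[0,L/2)\times(0,H)$, and their heights decrease with time. The area $HL/2$ is a standard exponential variable, independent of the points over $[0,L/2)$. Counting decreasing $k$-tuples gives
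$$\mathbb E\binom{N^-}{k}\le\frac{\mathbb E(HL/2)^k}{(k!)^2}=\frac1{k!},\qquad\text{so}\qquad\mathbb Ez^{N^-}\le e^{z-1}\quad(z\ge1).$$
The same bound holds for $\Lambda^+$, by symmetry. In particular, $\Lambda$ is locally finite.

Let $N_r=\#(\Lambda\cap[-r,0))$. Cover $[-r,0)$ by $\lceil2r/L\rceil$ consecutive intervals of length $L/2$. For each sign, the counts in intervals whose indices agree modulo $3$ are independent. Hölder's inequality over these six classes gives
$$\mathbb E\,C^{N_r}\le\exp\big(C^6\lceil2r/L\rceil\big).\tag{4}$$

**Step 2: coding one step.** Fix $(\tau,y)$ satisfying (3). Let $W$ be the process run for time $\tau$ from $y$, and let $V$ be an independent uniform variable. Let $g(\tau,y,\cdot)\in[0,1]$ be a jointly measurable density of $q(\tau)\rho$ with respect to $P_\tau(y,\cdot)$. The event
$$\mathcal C=\{V\le g(\tau,y,W_\tau)\}$$
has probability $q(\tau)$. When this is positive, the conditional law of $W_\tau$ given $\mathcal C$ is $\rho$.

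We recode $(W,V)$ as a single variable $U$, using Lemma 1.

- On $\mathcal C$, the conditional law of $(W,V)$ given $W_\tau$ is diffuse. Recode it as a uniform variable $U'$. Then $(W_\tau,U')$ has law $\rho\otimes\mathrm{Leb}$. Recode this pair as a uniform variable $U\in[0,q(\tau)]$, by a map that does not depend on $y$.
- On $\mathcal C^c$, the conditional law of $(W,V)$ is diffuse. Recode it as a uniform variable $U\in(q(\tau),1]$.

Then $U$ is uniform on $[0,1]$, and $(\tau,y,U)$ determines $(W,V)$. If $U\le q(\tau)$, then $(\tau,U)$ alone determines the endpoint $W_\tau$.

**Step 3: the map.** Write $\Lambda=\{t_i\}$ in increasing order, and put $\tau_i=t_i-t_{i-1}$. Let $W_i$ be the content of $(t_{i-1},t_i)$, and let $V_i$ be the mark of the point at time $t_i$. Apply Step 2 to $(W_i,V_i)$, with parameter $(\tau_i,X_{t_{i-1}})$, to obtain $U_i$. The output is $\mathcal N$ with each mark $V_i$ replaced by $U_i$. This map has radius at most $3L+1$.

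Condition on all times and heights, and on the marks of the points whose times are not in $\Lambda$. By the Markov property, each $U_i$ is uniform and independent of $(W_j,V_j)_{j<i}$. Hence the $U_i$ are i.i.d. uniform, and the output has the law of $\mathcal N$.

**Step 4: the inverse.** The output determines $\Lambda$. Suppose that some step $[t_{i-1},t_i]\subset[-r,0)$ has $U_i\le q(\tau_i)$. Then we can recover $X_{t_i}$, and decode $(W_j,V_j)$ successively for $j>i$. This determines the input on $[0,1]$ within radius $r+3L+1$.

There are at most $N_r$ steps inside $[-r,0)$, and their total length is at least $r-4L$. By (3) and (4), the probability that none of them has $U_i\le q(\tau_i)$ is
$$\mathbb E\prod_i(1-q(\tau_i))\le e^{-\lambda(r-4L)}\,\mathbb EC^{N_r}=O\big(e^{-(\lambda-2C^6/L)r}\big).$$
For large $L$, the map is therefore a.s. invertible, and its inverse has exponent $\gamma$. ∎

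Composing Propositions 9 and 10 proves the existence statement in Theorem C(a). For (b), compose the isomorphisms $X\to\mathcal N\to Y$. In each direction the first map has bounded radius, so (1) gives the stated exponents.

### 6.3. The spectral obstruction

Bounding coding radii from below by correlations is a familiar idea. Here we expand the correlation in the eigenfunctions of the source.

**Proof of Theorem C(c).** Let $Y$ be the image of $X$ under a factor map with exponent $\gamma$ and radius $R$. Let $f_1,\dots,f_m$ be orthonormal eigenfunctions of $Y$ with a common eigenvalue $\kappa<\gamma$. The bounded column vector $F=(f_1(Y_0),\dots,f_m(Y_0))^{\mathsf T}$ satisfies
$$\mathbb E\big[F\,(F\circ\theta_n)^{\mathsf T}\big]=e^{-\kappa n}I_m.\tag{5}$$
Put $F_j=F\mathbf 1_{\{R=j\}}$. It is a function of $X|_{[-j,j]}$, and $\mathbb E|F_j|=O(e^{-\gamma j})$. Expand the left side of (5) as the sum over $j,k\ge1$ of $\mathbb E[F_j(F_k\circ\theta_n)^{\mathsf T}]$.

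*Terms with $j+k\ge n$.* Their total is $O(\mathbb P(R+R\circ\theta_n\ge n))$. For $j<n$, the event $\{R=j\}$ is determined by $X|_{(-\infty,j]}$. The event $\{R\circ\theta_n\ge n-j\}$ is the complement of $\{R\circ\theta_n\le n-j-1\}$, so it is determined by $X|_{[j+1,\infty)}$. The Markov property gives
$$\mathbb P(R+R\circ\theta_n\ge n)\le\mathbb P(R\ge n)+\|p_1\|_\infty\sum_{j<n}\mathbb P(R=j)\,\mathbb P(R\ge n-j)=O(ne^{-\gamma n}).$$

*Terms with $j+k<n$.* Set
$$a_{ij}=\mathbb E[F_j\varphi_i(X_j)]=O(e^{-\gamma j}),\qquad b_{ik}=\mathbb E[F_k\varphi_i(X_{-k})]=O(e^{-\gamma k}).$$
Apply the Markov property at times $j$ and $n-k$, and then (2). Uniformly in $j$ and $k$,
$$\mathbb E\big[F_j(F_k\circ\theta_n)^{\mathsf T}\big]=\sum_{\lambda_i<\gamma}e^{-\lambda_i(n-j-k)}a_{ij}b_{ik}^{\mathsf T}+O(e^{-\gamma n}).$$

For $\lambda_i<\gamma$, the series $a_i=\sum_je^{\lambda_ij}a_{ij}$ and $b_i=\sum_ke^{\lambda_ik}b_{ik}$ converge. Extending the sum of the main terms to all $j,k$ changes it by $O(ne^{-\gamma n})$. Therefore
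$$e^{-\kappa n}I_m=\sum_{\lambda_i<\gamma}e^{-\lambda_in}a_ib_i^{\mathsf T}+O(n^2e^{-\gamma n}).$$
There are finitely many main terms, and all their rates are less than $\gamma$. Comparing coefficients gives
$$I_m=\sum_{i:\lambda_i=\kappa}a_ib_i^{\mathsf T}.$$
Each summand has rank at most one, so at least $m$ of the $\lambda_i$ equal $\kappa$. This proves (c).

If the source is $\mathcal N$ or $\Pi$, disjoint time intervals are independent. The same computation then applies with the single main term $\lambda_0=0$, $\varphi_0=1$. So the target has no eigenvalue in $(0,\gamma)$. This is the remaining assertion of (a). ∎

## References

[AN] K. B. Athreya and P. Ney, A new approach to the limit theory of recurrent Markov chains, *Trans. Amer. Math. Soc.* 245 (1978), 493–501.

[AS] O. Angel and Y. Spinka, Markov chains with exponential return times are finitary, *Ergodic Theory Dynam. Systems* 41 (2021), 2918–2926.

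[Ba] K. Ball, Poisson thinning by monotone factors, *Electron. Commun. Probab.* 10 (2005), 60–69.

[BC] K. Burdzy and Z.-Q. Chen, Discrete approximations to reflected Brownian motion, *Ann. Probab.* 36 (2008), 698–727.

[BH] R. F. Bass and P. Hsu, Some potential theory for reflecting Brownian motion in Hölder and Lipschitz domains, *Ann. Probab.* 19 (1991), 486–508.

[CGT] J.-R. Chazottes, S. Gallo and D. Takahashi, Finitary coding and Gaussian concentration for random fields, arXiv:2602.14618.

[KS] Z. Kosloff and T. Soo, Finitary isomorphisms of Brownian motions, *Ann. Probab.* 48 (2020), 1966–1979.

[MT] S. Meyn and R. L. Tweedie, *Markov Chains and Stochastic Stability*, 2nd ed., Cambridge University Press, 2009.

[Nu] E. Nummelin, A splitting technique for Harris recurrent Markov chains, *Z. Wahrsch. Verw. Gebiete* 43 (1978), 309–318.

[OS] D. S. Ornstein and P. C. Shields, Mixing Markov shifts of kernel type are Bernoulli, *Advances in Math.* 10 (1973), 143–146.

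[PW] J. G. Propp and D. B. Wilson, Exact sampling with coupled Markov chains and applications to statistical mechanics, *Random Structures Algorithms* 9 (1996), 223–252.

[Ru] D. J. Rudolph, A mixing Markov chain with exponentially decaying return times is finitarily Bernoulli, *Ergodic Theory Dynam. Systems* 2 (1982), 85–97.

[Sp1] Y. Spinka, Finitary isomorphisms of renewal point processes and continuous-time regenerative processes, *Israel J. Math.* 249 (2022), 857–897. Numbering follows arXiv:1912.03786.

[Sp2] Y. Spinka, A new proof of finitary isomorphism for Markov chains, arXiv:2506.04069.

[SW] T. Soo and A. Wilkens, Finitary isomorphisms of Poisson point processes, *Ann. Probab.* 47 (2019), 3055–3081.
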